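\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Av{\operatorname{Av}}
\newcommand\Op{\operatorname{Op}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\g{{\mathfrak g}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fd{{\mathfrak d}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fq{{\mathfrak q}}
\newcommand\fr{{\mathfrak r}}
\newcommand\fs{{\mathfrak s}}
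\newcommand\CA{{\mathcal A}}
\newcommand\K{{\mathcal K}}
\newcommand\CO{{\mathcal O}}
\newcommand\CQ{{\mathcal Q}}
\newcommand\X{{\mathcal X}}
\newcommand\cc{{\mathsf c}}
\newcommand\tD{{\tilde\Delta}}
\newcommand\eps{\varepsilon}
\newcommand\vf{\varphi}

\begin{document}

\title[Quantization of complete Poisson--Lie groups]{Quantization of complete nilpotent Poisson--Lie groups and related solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complete simply connected Poisson--Lie group such that the double of its Lie bialgebra contains a Lagrangian ideal. We prove that $G$ is the classical limit, in operator norm, of a family of locally compact quantum groups. This applies to:
\begin{enumerate}
\item all complete Poisson--Lie structures on simply connected nilpotent groups;
\item all complete Poisson--Lie structures with solvable double on simply connected completely solvable groups;
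\item all involutive Lie bialgebra structures on completely solvable Lie algebras, for which completeness is automatic.
\end{enumerate}
The cobracket is not assumed to come from an $r$-matrix or from an extension of Lie bialgebras. If $G$ and its dual are unimodular, we get Kac algebras. If the double is nilpotent, the irreducible representations of the quantized function algebra correspond to the symplectic leaves of $G$.

The main tool is a construction of locally compact quantum groups from factorizations $H=PQ$ of Lie groups in which $P\cap Q$ may be nontrivial, provided it is unimodular and its twisted group von Neumann algebra is a type I factor.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Every Lie bialgebra has a formal quantization~\cite{EK}. No theorem of comparable scope is known if one asks for a locally compact quantum group in the sense of Kustermans and Vaes~\cite{KV}, and noncompact Poisson--Lie groups have been quantized one family at a time. For recent progress on split semisimple groups see~\cite{DSSV,DJM}.

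For nilpotent and solvable groups there are two general methods. The cocycle bicrossed product construction~\cite{Kac,VV} starts from a matched pair of groups. It requires the Lie bialgebra to be an extension of one with zero cobracket by one with zero bracket. Twisting a group by a dual $2$-cocycle, or reflecting it across a Galois object~\cite{Ri,DC}, is designed for triangular structures. Bieliavsky, Gayral, Neshveyev and Tuset~\cite{BGNT1} showed that a Galois object arises whenever a twisted group von Neumann algebra is a type I factor, and that for a class of subgroups of affine groups the two methods give the same result. This line of work was continued in~\cite{GM,BGNT2,BGNT3}, and particular nilpotent groups were treated in~\cite{SZ,Kah}. But a general cobracket is of neither kind. As far as we know, existence of a quantization has been open even for Lie bialgebras with nilpotent double.

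In this paper we quantize every complete simply connected Poisson--Lie group whose double has a Lagrangian ideal. In particular, \emph{every complete simply connected nilpotent Poisson--Lie group is the classical limit of locally compact quantum groups}. For a nilpotent group completeness holds automatically if the dual group is unimodular.

The idea is to divide the double by the ideal. The group and its dual then turn into subgroups $P$ and $Q$ of a group $H=PQ$. They do not form a matched pair, but their intersection $S$ carries an invariant symplectic form, and completeness implies that its twisted group von Neumann algebra is a type I factor. The would-be bicrossed product contains two commuting copies of this factor, and their relative commutant is the required quantum group. The two methods above correspond to the extreme cases $S=\{e\}$ and $P=H$.

This scheme has a finite model, the group-theoretical fusion categories and their fiber functors, see Ostrik~\cite{Os} and Izumi--Kosaki~\cite{IK}. Weak Hopf algebras of finite double groupoids were studied by Andruskiewitsch and Natale~\cite{AN}. Lagrangian ideals of nilpotent and solvable quadratic Lie algebras were found by Bordemann~\cite{Bo}. The categorical counterpart is in~\cite{DGNO}, and the idea of relating finite Lie bialgebras with nilpotent double to semisimple Hopf algebras is, to our knowledge, due to Drinfeld. We also use Mackenzie's duality for double Lie groupoids~\cite{Mk} as a guide, and the groupoid approach to quantization~\cite{LR,Ha}.

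\medskip

The paper is arranged as follows. Section~\ref{sec:prelim} fixes the meaning of quantization. In Section~\ref{sec:constr} we construct a locally compact quantum group, with explicit Haar weights, from a twisted factorization $H=PQ$ (Theorem~\ref{thm:lcqg}).

\smallskip

In Section~\ref{sec:int} we obtain such a factorization from a Lie bialgebra and recover the Poisson--Lie group from it (Proposition~\ref{prop:poisson}). The classical limit is established in Section~\ref{sec:limit}, which gives the main result (Theorem~\ref{thm:main}).

\smallskip

In Section~\ref{sec:appl} we verify the hypotheses for the three classes listed in the abstract (Theorem~\ref{thm:classes}) and prove the statements on Kac algebras and symplectic leaves (Theorem~\ref{thm:kac}). Incomplete structures, such as the Jordanian one on the connected $ax+b$ group, and doubles without a Lagrangian ideal are not covered. Nor do we compare our quantization with that of~\cite{EK} beyond the first order.

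\section{Preliminaries}\label{sec:prelim}

Let $(\g,\delta)$ be a finite dimensional real Lie bialgebra and $\fd=\g\oplus\g^*$ its double, with the invariant form $\langle\cdot,\cdot\rangle$. A subspace of $\fd$ is \emph{Lagrangian} if it equals its orthogonal complement. Let $G$, $G^*$ and $D$ be the simply connected groups of $\g$, $\g^*$ and $\fd$. The cobracket determines a unique multiplicative Poisson structure on $G$~\cite{LW}. We call $G$ \emph{complete} if the product map $G\times G^*\to D$ is a diffeomorphism.

A locally compact quantum group is a von Neumann algebra with a normal unital coassociative coproduct that has left and right invariant normal semifinite faithful (n.s.f.) weights~\cite{KV}.

\begin{definition}\label{def:q}
A \emph{quantization} of $G$ is a family of locally compact quantum groups $(M_\hbar,\Delta_\hbar)$, $0<\hbar\le1$, with linear $*$-preserving maps $\CQ=\CQ_\hbar\colon C_c^\infty(G)\to M_\hbar$, such that for $f,f_1,f_2\in C_c^\infty(G)$ and $\hbar\to0$:
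\begin{enumerate}
\item[(Q1)] $\|\CQ(f)\|\to\|f\|_\infty$ and $\|\CQ(f_1)\CQ(f_2)-\CQ(f_1f_2)\|\to0$;
\item[(Q2)] $\|\frac i\hbar[\CQ(f_1),\CQ(f_2)]-\CQ(\{f_1,f_2\})\|\to0$;
\item[(Q3)] if $F(g_1,g_2)=f(g_1g_2)f_1(g_1)f_2(g_2)$, then for all $F'$ in the algebraic tensor square of $C_c^\infty(G)$,
$$
\big\|\Delta_\hbar(\CQ(f))\big(\CQ(f_1)\otimes\CQ(f_2)\big)-(\CQ\otimes\CQ)(F')\big\|\to\|F-F'\|_\infty.
$$
\end{enumerate}
\end{definition}

Let $\Gamma$ be a Lie groupoid with a smooth left Haar system $d\gamma$ and a smooth positive measure $da$ on its base, and let $\hat\Gamma$ be a central extension of $\Gamma$ by $\R$. A \emph{kernel} is a smooth function $k$ on $\hat\Gamma$, compactly supported modulo $\R$, with $k(r+\gamma)=e^{-ir/\hbar}k(\gamma)$. The kernels form a left Hilbert algebra under convolution~\cite{Re}. The associated n.s.f.\ weight $\Phi$ on its von Neumann algebra $W^*_\hbar(\hat\Gamma)$ satisfies
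$$
\Phi(k)=\int k(1_a)\,da
$$
for every kernel that is positive as an operator. We denote the modular function of $\Gamma$ by $\nabla$.

Let $\hat\CA$ be the Lie algebroid of $\hat\Gamma$. The \emph{phase space} $\X(\hat\Gamma)$ is the Poisson submanifold of $\hat\CA^*$ formed by the functionals equal to $1$ on $1\in\R$. Choose an $\R$-equivariant tubular neighbourhood of the units and a cutoff function $\chi$ for it. For $F\in C_c^\infty(\X(\hat\Gamma))$ put
$$
\Op(F)(v)=\chi(v)(2\pi\hbar)^{-\dim\X_a}\int_{\X_a}e^{-i\alpha(v)/\hbar}F(\alpha)\,d\alpha,\qquad v\in\hat\CA_a.
$$
Let $\Psi(\hat\Gamma)$ consist of the families of kernels $x=(x_\hbar)$ that are supported in a fixed compact set and have an asymptotic expansion $\sum_{j\ge0}\hbar^j\Op(F_j)$ in the $C^\infty$-topology, with all $F_j$ supported in one compact set. The smallest such set is the \emph{microsupport}, $\sum\hbar^jF_j$ is the \emph{full symbol}, and $\sigma(x)=F_0$ is the \emph{symbol}. We call $x$ \emph{negligible} if all $F_j$ vanish.

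\begin{lemma}\label{lem:calc}
{\rm(i)} The space $\Psi(\hat\Gamma)$ is a $*$-algebra and $\sigma$ is a $*$-homomorphism. They are independent of the tubular neighbourhood, as is the microsupport. We have $\|x_\hbar\|\to\|\sigma(x)\|_\infty$, and $\frac i\hbar[x,y]$ lies in $\Psi(\hat\Gamma)$ and has symbol $\{\sigma(x),\sigma(y)\}$.

{\rm(ii)} Let $j\colon\hat\Gamma'\to\hat\Gamma$ be a homomorphism that is the identity on the base and on $\R$. For $x'\in\Psi(\hat\Gamma')$ and $x\in\Psi(\hat\Gamma)$ the convolution $x'x$ lies in $\Psi(\hat\Gamma)$. Its full symbol is given by bidifferential operators, and
$$
\sigma(x'x)(\alpha)=\sigma(x')(j^*\alpha)\,\sigma(x)(\alpha).
$$
If the full symbol of $x'$ is $1$ near the image of the microsupport of $x$, then $x'x-x$ is negligible.
\end{lemma}

\bp
This is the standard semiclassical calculus, cf.~\cite{LR}, and the twist does not affect the argument. Substitute $\hbar v$ and $\hbar w$ for the variables in the convolution integral. The product $j(\hbar w)^{-1}(\hbar v)$, including its component in $\R$, is $\hbar(v-j(w))+O(\hbar^2)$. So the integrand, phase included, has a Taylor expansion in $\hbar$. The coefficients are polynomials in $v,w$ times derivatives of Fourier transforms of the symbols, and the rapid decay of the latter controls the remainders. The Fourier transform turns each term into a bidifferential operator. This gives (ii), where for the last claim we may by locality replace $x'$ by the delta function of the units. For $j$ the identity map, the antisymmetric part of the first order term is the linear Poisson bracket. Adjoints and changes of coordinates are handled in the same way.

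The fibrewise $L^1$-norms show that $\|x_\hbar\|=O(1)$. If $C>\|\sigma(x)\|_\infty$, there is $y$ with $C^2-x^*x=(C-y)^*(C-y)+O(\hbar)$, so $\limsup\|x_\hbar\|\le C$. The lower bound follows from $\Phi(y^*x^*xy)\le\|x\|^2\Phi(y^*y)$ on taking leading terms.
\ep

These expansions are uniform in compact sets of parameters. Multiplying the kernels by a smooth function equal to $1$ on the units preserves $\Psi$ and $\sigma$. In (ii) it is enough that $x'$ satisfy the support conditions over compact subsets of the base.

\section{Quantum groups defined by factorizations}\label{sec:constr}

\subsection{Squares}

Let $P\to H$ and $Q\to H$ be homomorphisms of second countable Lie groups that are injective on the Lie algebras and satisfy $PQ=H$. Put $S=P\times_HQ$. The product maps $P\times Q\to H$ and $Q\times P\to H$ are principal $S$-bundles. Consider the manifold
$$
\Gamma=\{(a,b,b',a')\in P\times Q\times Q\times P\mid ab=b'a'\text{ in }H\}.
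$$
We view its points as squares with top $a$, right side $b$, left side $b'$ and bottom $a'$. They can be composed vertically and horizontally:
\begin{align*}
(a,b_1,b_1',a')(a',b_2,b_2',a'')&=(a,b_1b_2,b_1'b_2',a''),\\
(a_1,b,b',a_1')\circ(a_2,b'',b,a_2')&=(a_1a_2,b'',b',a_1'a_2').
\end{align*}
These are groupoid structures over $P$ and $Q$, related by the interchange law
$$
(\gamma_1\circ\gamma_2)(\gamma_3\circ\gamma_4)=\gamma_1\gamma_3\circ\gamma_2\gamma_4.
$$
Unless stated otherwise we use the vertical one, with the top as range.

A \emph{twist} is a principal $\R$-bundle $\hat\Gamma\to\Gamma$ with smooth lifts of both groupoid structures that are central extensions and satisfy the interchange law. We fix one. Its vertical units satisfy $1_{a_1}\circ1_{a_2}=1_{a_1a_2}$.

The lifts of the squares $(s,e,s,e)$, $s\in S$, form a central extension $\hat S$ of $S$ under the product $(s,t)\mapsto(s\circ1_t)t$. Denoting the horizontal inverse by $\vee$, we define for $s\in\hat S$ the bisections
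$$
\lambda_s(a)=s\circ1_a,\qquad\rho_s(a)=1_a\circ s^\vee.
$$
They cover the maps $a\mapsto sa$ and $a\mapsto as^{-1}$. By the interchange law, $\lambda$ and $\rho$ are commuting homomorphisms. An element $r\in\R$ acts through them as $r$ and $-r$, respectively.

\begin{assumption}\label{ass}
The group $S$ is unimodular, and $\hat S$ has, up to equivalence, exactly one irreducible unitary representation $\pi\colon\hat S\to U(\K)$ with central character $e^{ir/\hbar}$.
\end{assumption}

Every separable representation with this character is then a multiple of $\pi$. In particular, $\pi$ is square-integrable modulo $\R$. If $d$ is its formal degree, then for $x\in B(\K)_+$ and any positive kernel $f$ on $\hat S$,
\begin{equation}\label{eq:schur}
\int_S\pi_sx\pi_s^*\,ds=d^{-1}\Tr(x)1,\qquad f(e)=d\Tr\pi(f).
\end{equation}

The squares with given top and right side form an $S$-torsor. We give $\Gamma$ the Haar system $d\gamma=db\,ds$ and its base the measure $da$, where $da$ and $db$ are left Haar measures. The bisections $\lambda_s$ and $\rho_s$ define unitaries in $N=W^*_\hbar(\hat\Gamma)$. Hence
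\begin{equation}\label{eq:M}
N=B(\K)\bar\otimes M\bar\otimes B(\bar\K),\qquad\lambda_s=\pi_s\otimes1\otimes1,\qquad\rho_s=1\otimes1\otimes\bar\pi_s,
\end{equation}
where $M$ is the relative commutant of these unitaries.

\subsection{The coproduct}

By a \emph{module} we mean a manifold $Z$ with a free proper action of $\Gamma$ whose anchor $Z\to P$ is a surjective submersion, together with a principal $\R$-bundle over $Z$ carrying a compatible action of $\hat\Gamma$. We write $L^2(Z)$ and $C_c^\infty(Z)$ for spaces of half-densities that are $\R$-equivariant in the same way as kernels. In terms of the fibres of the anchor, $L^2(Z)=\int^\oplus_PL^2(Z^a)\,da$, and kernels act by
$$
(k\xi)(a)=\int_{\Gamma^a}k(\gamma)\nabla(\gamma)^{-1/2}\,\gamma\xi(a')\,d\gamma.
$$
For $Z=\Gamma$ this is the standard representation of $N$. In general, decomposing along the orbits shows that it is quasi-equivalent to the integral over $z\in Z$ of the regular representations at the anchor of $z$. As the anchor is a surjective submersion, we get a faithful normal representation of $N$. Thus $L^2(Z)=\K\otimes E(Z)\otimes\bar\K$, with $M$ acting on $E(Z)$. Put $E=E(\Gamma)$.

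Let $\Gamma_2\subset\Gamma\times\Gamma$ be the closed subgroupoid of horizontally composable pairs. The kernel of $\circ\colon\Gamma_2\to\Gamma$ is swept out by the bisections $U_s=(\rho_s,\lambda_s)$, $s\in S$. The factorizations $\gamma=\gamma_1\circ\gamma_2$ with prescribed bottoms form an $S$-torsor, and likewise for tops. Therefore, given modules $Z$ and $Z'$, the quotient $Z\times_SZ'$ of $Z\times Z'$ by the $U_s$ carries the action
$$
(\gamma_1\circ\gamma_2)[z,z']=[\gamma_1z,\gamma_2z'].
$$
The same formula works for the $\R$-bundles. The action is free and proper because that of $\Gamma_2$ on $Z\times Z'$ is. So $Z\times_SZ'$ is a module, and this product of modules is associative.

Identify half-densities on $Z\times_SZ'$ with invariant ones on $Z\times Z'$, and put $\Av\zeta=\int_SU_s\zeta\,ds$ for $\zeta\in C_c^\infty(Z\times Z')$. Then $(\Av\zeta,\Av\zeta')=\int_S(U_s\zeta,\zeta')\,ds$. The orthogonality relations give an identification
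\begin{equation}\label{eq:fusion}
L^2(Z\times_SZ')=\K\otimes E(Z)\otimes E(Z')\otimes\bar\K,
\end{equation}
under which $\Av(\xi\otimes\eta)$ is $d^{-1/2}$ times the contraction of the two middle legs $\bar\K\otimes\K$ of $\xi\otimes\eta$.

The action of a kernel on this space is
\begin{equation}\label{eq:action}
(k\Av\zeta)(a_1,a_2)=\int_{\Gamma_2^{(a_1,a_2)}}k(\gamma_1\circ\gamma_2)J(\gamma_1,\gamma_2)\,(\gamma_1\otimes\gamma_2)\zeta(a_1',a_2')\,d\gamma_2\,ds.
\end{equation}
Here $J$ is the product of $\nabla(\gamma_1\circ\gamma_2)^{-1/2}$ and the half-density Jacobian along the fibres of $P\times P\to P$, taken transversally to the locally free action of $S$. It is a smooth positive homomorphism on $\Gamma_2$ that does not depend on $Z$ and $Z'$.

Let $\chi$ be a smooth function on $\Gamma_2$, properly supported along the orbits of left multiplication by the $U_s$, with integral $1$ over each orbit. Put $u=\chi\cdot k(\gamma_1\circ\gamma_2)$ and define $u\zeta$ by the right hand side of~\eqref{eq:action} with $u$ in place of $k$. Then $u\zeta\in C_c^\infty(Z\times Z')$ and
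\begin{equation}\label{eq:lift}
k\Av\zeta=\Av(u\zeta).
\end{equation}

\begin{proposition}
The representation $\tD$ of $N$ on $L^2(\Gamma\times_S\Gamma)$ has the form $\iota\otimes\Delta\otimes\iota$, where $\Delta\colon M\to M\bar\otimes M$ is a faithful normal unital coassociative $*$-homomorphism.
\end{proposition}

\bp
For $f\in C_c^\infty(Z)$ the map $k\mapsto kf$ extends to an intertwiner $R_f\colon L^2(\Gamma)\to L^2(Z)$. It is bounded, since by properness $R_f^*R_f$ is right convolution by a kernel. These intertwiners have total range, and for $Z=\Gamma$ they generate $N'$. They preserve $C_c^\infty$ and are given by equivariant fields of operators over $P$. So $R_f\otimes R_{f'}$ commutes with $U_s$ and with the operators $u$. By~\eqref{eq:lift} the induced map
$$
\K\otimes E\otimes E\otimes\bar\K\to\K\otimes E(Z)\otimes E(Z')\otimes\bar\K
$$
intertwines the representations of $N$.

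For $Z=Z'=\Gamma$ this shows that $\tD(N)$ commutes with $M'\otimes M'$. As $\tD(\lambda_s)$ and $\tD(\rho_s)$ act by $\pi_s$ and $\bar\pi_s$ on the outer legs, $\tD$ has the stated form. For general $Z$ and $Z'$ it shows that $M$ acts on~\eqref{eq:fusion} through $\Delta$. Hence $(\Delta\otimes\iota)\Delta$ and $(\iota\otimes\Delta)\Delta$ both describe the action of $M$ on $L^2(\Gamma\times_S\Gamma\times_S\Gamma)$, in the same identification given by averaging over $S\times S$.
\ep

\subsection{Haar weights}

Conjugation by $\lambda_s$ preserves $da$, $db$ and $ds$, and conjugation by $\rho_s$ multiplies them by constants. So the modular group of $\Phi$ fixes $\lambda_s$ and multiplies $\rho_s$ by scalars. On $B(\bar\K)$ it is therefore implemented by the powers of a positive operator $h$ affiliated with $B(\bar\K)$. The centralizer of $\Phi(h^{-1}\,\cdot)$ contains both type I factors in~\eqref{eq:M}. It follows that
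$$
\Phi=\Tr\otimes\vf\otimes\theta,\qquad\theta=\Tr(h\,\cdot),
$$
for an n.s.f.\ weight $\vf$ on $M$.

\begin{theorem}\label{thm:lcqg}
Under Assumption~\ref{ass}, $(M,\Delta)$ is a locally compact quantum group with left Haar weight $\vf$.
\end{theorem}

\bp
For $\xi\in C_c^\infty(\Gamma)$ put $L_\xi\eta=\Av(\xi\otimes\eta)$. If $\xi$ is viewed as a Hilbert--Schmidt operator $\K\to\K\otimes E$, then $L_\xi=d^{-1/2}\xi\otimes1\otimes1$. Hence for $x\in N_+$,
$$
d\,\Phi(L_\xi^*\tD(x)L_\xi)=(\omega_\xi\otimes\vf\otimes\theta)\tD(x)=:\psi_1(x),
$$
where $\omega_\xi=\Tr(\xi^*\cdot\xi)$ on $B(\K)\bar\otimes M$. Let $\omega_\xi^0$ be the restriction of $\omega_\xi$ to $B(\K)$ and put $\psi_2=\omega_\xi^0\otimes\vf\otimes\theta$. We claim that $\psi_1=\psi_2$ on positive elements of finite weight.

By~\eqref{eq:action}, for a kernel $k$ the operator $L_{\xi'}^*\tD(k)L_\xi$ is given by the kernel
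\begin{equation}\label{eq:slice}
k'(\gamma_2)=\nabla(\gamma_2)^{1/2}\int k(\gamma_1\circ\gamma_2)J(\gamma_1,\gamma_2)\big(\gamma_1\xi(a_1'),\xi'(a_1)\big)\,da_1\,ds.
\end{equation}
The integral runs over the squares $\gamma_1$ whose right side is the left side of $\gamma_2$. Let $k$ be positive and $\xi'=\xi$. If $\gamma_2=1_{a_2}$, then $\gamma_1=\lambda_s(a_1')$ and $\gamma_1\circ\gamma_2=\lambda_s(a_1'a_2)$. Moreover $J(\gamma_1,\gamma_2)=1$, since $\lambda_s$ preserves all the measures involved. By left invariance of $da_2$ we get
$$
\Phi(k')=\int_Sk_0(s)(\lambda_s\xi,\xi)\,ds=\omega_\xi^0(\pi(k_0)),\qquad\text{where}\quad k_0(s)=\int_Pk(\lambda_s(a))\,da.
$$
On the other hand, for any kernel $f$ on $\hat S$,
$$
\Phi(\lambda(f)^*k\lambda(f))=(f^*k_0f)(e)=d\Tr\big(\pi(f)^*\pi(k_0)\pi(f)\big).
$$
Hence $(\iota\otimes\vf\otimes\theta)(k)=d\,\pi(k_0)$, and $\psi_1(k)=\psi_2(k)$.

Now let $\Phi(x^*x)<\infty$. There is a bounded sequence of kernels $k_n$ converging to $x$ strongly and in the GNS-norm of $\Phi$~\cite[Chapters~VI, VII]{Ta}. As $\psi_2\le\|\xi\|^2\Phi$ and $\psi_1$ is lower semicontinuous, $k_n\to x$ in the seminorms defined by both $\psi_1$ and $\psi_2$. This proves the claim.

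Apply it to $p\otimes m\otimes p'$, where $p$ and $p'$ are rank one projections, $\theta(p')<\infty$, and $m\in M_+$ satisfies $\vf(m)<\infty$. The closed quadratic form $p\otimes(\iota\otimes\vf)\Delta(m)\otimes1$ then agrees with $\vf(m)\,p\otimes1\otimes1$ on the dense subspace $C_c^\infty(\Gamma)$. So $(\iota\otimes\vf)\Delta(m)=\vf(m)1$.

Since we work with half-densities, $N$ and $\tD$ do not depend on the choice of measures. The mirror image of the above argument, with a right Haar measure on $P$ and the Haar system $db'\,ds$, gives a right invariant n.s.f.\ weight.
\ep

\section{Integration of Lie bialgebras}\label{sec:int}

In this section and the next we make the following assumption.

\begin{assumption}\label{ass2}
The Poisson--Lie group $G$ is complete, and $\fd$ has a Lagrangian ideal $\fa$.
\end{assumption}

\subsection{The factorization}

Invariance of the form implies that $\fa$ is abelian. Put $\fh=\fd/\fa$ and identify $\fa$ with $\fh^*$. Choosing a Lagrangian complement, we write $\fd=\fh\oplus\fh^*$. For $u_i=X_i+\xi_i$ we have
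\begin{equation}\label{eq:bracket}
\langle[u_1,u_2],u_3\rangle=\omega(X_1,X_2,X_3)+\xi_1([X_2,X_3])+\xi_2([X_3,X_1])+\xi_3([X_1,X_2]),
\end{equation}
where $\omega$ is a $3$-cocycle on $\fh$ and the brackets on the right are those of $\fh$.

Let $\fp$ and $\fq$ be the images of $\g$ and $\g^*$ in $\fh$, and $\fs=\fp\cap\fq$. Then $\g\cap\fa=\fp^\perp$, the annihilator of $\fp$. Define a skew form $\psi_P$ on $\fp$ by
$$
\psi_P(X',X)=\xi(X')\quad\text{for}\quad X+\xi\in\g.
$$
As~\eqref{eq:bracket} vanishes on $\g$, we have $d\psi_P=\omega|_\fp$. Define $\psi_Q$ on $\fq$ in the same way, and put $\psi=(\psi_P-\psi_Q)|_\fs$. We view all these as left invariant differential forms.

A connected normal subgroup of a simply connected Lie group is closed, and both it and the quotient are simply connected. So $A=\exp\fa$ is a vector group, and
$$
H=D/A,\qquad P=G/\exp\fp^\perp,\qquad Q=G^*/\exp\fq^\perp
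$$
are simply connected. By completeness $PQ=H$. As before, let $S=P\times_HQ$.

\begin{lemma}\label{lem:S}
The affine coadjoint action of $S$ on $\fs^*$ defined by $\psi$ is simply transitive. The group $S$ is simply connected, solvable and unimodular.
\end{lemma}

\bp
The group $G\times G^*$ acts simply transitively on $D$ by $x\mapsto gx(g^*)^{-1}$. Hence $G\times_HG^*$ acts simply transitively on $A$, and it does so by affine maps. Its subgroup $\exp\fp^\perp\times\exp\fq^\perp$ acts by the translations in $\fp^\perp\oplus\fq^\perp=\fs^\perp$. So the quotient $S$ acts simply transitively on $A/\fs^\perp=\fs^*$. The linear part of this action is coadjoint, and $X\in\fs$ moves the origin with velocity $\psi(\cdot,X)$.

A simply transitive group of affine maps is solvable~\cite{Au}, and for such a group the determinant of the infinitesimal action $\fs\to T_\kappa\fs^*=\fs^*$ is independent of $\kappa$~\cite{He}. Replacing $\kappa$ by $s\kappa$ multiplies this determinant by $(\det\Ad s)^{-2}$. So $S$ is unimodular.
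\ep

\subsection{The twist}

A \emph{filling} is a piecewise smooth map $f\colon[0,1]^2\to H$, $(t,y)\mapsto f(t,y)$, such that $f(0,0)=e$, $X_t=f^{-1}\partial_tf$ lies in $\fp$ for $y=0,1$, and $X_y=f^{-1}\partial_yf$ lies in $\fq$ for $t=0,1$. Integrating along the four sides in $P$ and $Q$ we get a square in $\Gamma$, with the top at $y=0$. For a family $f_\tau$ of fillings of the same square put $X_\tau=f^{-1}\partial_\tau f$ and
\begin{equation}\label{eq:Theta}
\Theta(\tau)=\iint\omega(X_\tau,X_t,X_y)\,dt\,dy-\int_0^1\big[\psi_P(X_\tau,X_t)\big]_{y=0}^{y=1}dt+\int_0^1\big[\psi_Q(X_\tau,X_y)\big]_{t=0}^{t=1}dy.
\end{equation}
Let $\hat\Gamma$ be the set of pairs $(f,r)$, $r\in\R$, modulo the relation $(f_0,r)\sim(f_1,r+\int_0^1\Theta\,d\tau)$.

\begin{proposition}\label{prop:twist}
Concatenating fillings and adding the numbers $r$ makes $\hat\Gamma$ a twist. The group $\hat S$ is a central extension of $S$ with Lie algebra cocycle $\pm\psi$.
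\end{proposition}

\bp
The groups $P$, $Q$ and $H$ are $2$-connected. So every square has a filling, and any two fillings of it are homotopic. For a loop of fillings the four sides sweep out $2$-spheres in $P$ and $Q$. These bound $3$-chains there, and by Stokes' theorem $\int\Theta\,d\tau$ is the integral of $\omega$ over a $3$-cycle in $H$. Now $H_3(H)=\pi_3(H)=\pi_3(D)$ is generated by the images of $\pi_3(G)$ and $\pi_3(G^*)$, and $\omega$ is exact on $P$ and $Q$. So the integral vanishes. Thus $\hat\Gamma\to\Gamma$ is a principal $\R$-bundle, with charts given by smooth local families of fillings.

To compose two squares, fill them so that the paths on the common side agree. Homotopies of fillings can be chosen to agree there too, and then the terms of~\eqref{eq:Theta} for that side cancel. So both compositions are well-defined and smooth. As $\Theta$ vanishes on reparametrizations and retracings, they satisfy the groupoid axioms and the interchange law.

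For fillings with values in $S$ we may use $\omega=d\psi_Q$ and subtract $\int f^*\psi_Q$ from $r$. This replaces $\Theta$ by $-\int[\psi(X_\tau,X_t)]_{y=0}^{y=1}dt$. The squares $(s,e,s,e)$ can be filled with a constant path at the bottom. So $\hat S$ consists of pairs formed by a path in $S$ and a real number, multiplied by concatenation, and two paths with the same end are compared by the integral of $\psi$ over a disc. This is the usual model of the central extension defined by $\pm\psi$.
\ep

By Lemma~\ref{lem:S}, $S$ acts simply transitively on $\CO=\X(\hat S)$. A Haar measure on $S$ determines a dual Lebesgue measure on $\CO$. We normalize it so that the orbit maps $S\to\CO$ preserve measure.

\begin{proposition}\label{prop:core}
Assumption~\ref{ass} holds for all $\hbar>0$, and $d^{-2}=(2\pi\hbar)^{\dim S}$. In particular,
\begin{equation}\label{eq:weyl}
d^{-1}\Tr\pi(x^*x)\to\int_\CO|\sigma(x)|^2\quad\text{for}\quad x\in\Psi(\hat S).
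\end{equation}
If $c\in\Psi(\hat S)$ is self-adjoint and supported in a small enough neighbourhood of $e$, then for all sufficiently large compact sets $C\subset S$,
\begin{equation}\label{eq:tail}
\Big\|\int_{S\setminus C}\pi(c)\pi_s\pi(c)^2\pi_s^*\pi(c)\,ds\Big\|=O(\hbar^\infty).
\end{equation}
\end{proposition}

\bp
We prove by induction on the dimension that a central extension of a solvable group acting simply transitively on $\CO$ has a unique irreducible representation with the given central character. Let $\fn$ be a minimal ideal of $\fs$. It is abelian of dimension at most $2$. Let $\hat\fn$ be its preimage in $\hat\fs$. The group $S$ acts transitively on the affine space $\CO|_{\hat\fn}$, so the stabilizer $S_1$ of a point $\kappa$ of this space is simply connected. It acts simply transitively on the fibre of $\CO$ over $\kappa$.

If $\psi|_\fn=0$, then $\exp\hat\fn$ is abelian. Mackey's theorem reduces the problem to a central extension of $S_1/\exp\fn$. This group acts transitively on its phase space, an affine space of the same dimension, and so the action is simply transitive. If $\psi|_\fn\ne0$, then $\exp\hat\fn$ is a Heisenberg group and $S=\exp\fn\rtimes S_1$. As $S_1$ is simply connected, the metaplectic representation extends the Schr\"odinger representation to $\exp\hat\fn\rtimes S_1$. This reduces the problem to $\hat S_1$, which again acts simply transitively on its phase space. In both cases the induction hypothesis applies.

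Let $\mathfrak u\subset\fs$ be the set of $X$ such that all eigenvalues $z$ of $\ad X$ satisfy $|\operatorname{Im}z|<\pi$. It is open and $\Ad$-invariant, and $\exp$ maps it diffeomorphically onto an open set~\cite[Section~2.14]{Va}. Let $j$ be the Jacobian of $\exp$. For a kernel $x$ supported over $\exp\mathfrak u$ put
$$
F_x(\kappa)=\int_{\hat\fs/\R}x(\exp X)e^{i\kappa(X)/\hbar}j(X)^{1/2}\,dX,\qquad\kappa\in\CO.
$$
This transform is $S$-equivariant. With $n=\dim S$, Fourier inversion gives $x(e)=(2\pi\hbar)^{-n}\int F_x$, and
$$
d\Tr\big(\pi(y)\pi_s\pi(x)\pi_s^*\big)=(2\pi\hbar)^{-n}\int_\CO F_y(\kappa)F_x(s^{-1}\kappa)\,d\kappa
$$
for positive $x$ and $y$. The map $(s,\kappa)\mapsto(s^{-1}\kappa,\kappa)$ is a measure preserving bijection $S\times\CO\to\CO\times\CO$. So the integral of the right hand side over $S$ is $(2\pi\hbar)^nx(e)y(e)$. By~\eqref{eq:schur} that of the left hand side is $d^{-2}x(e)y(e)$. This gives the value of $d$, and hence~\eqref{eq:weyl}.

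For $x=y=c^2$ the function $F_x$ is bounded in $L^1(\CO)$ as $\hbar\to0$, and it is $O(\hbar^\infty)$ in $L^1$ outside a compact set $K$. If $C$ contains all $s$ with $sK\cap K\ne\emptyset$, then the trace of the positive operator in~\eqref{eq:tail} is $O(\hbar^\infty)$.
\ep

\subsection{The phase space}

Write $\X=\X(\hat\Gamma)$. The bisections $\lambda$ and $\rho$ define a map $\mu=(\mu_L,\mu_R)\colon\X\to\CO\times\CO$, where $\mu_L(\alpha)=\alpha\circ d\lambda$ and $\mu_R(\alpha)=-\alpha\circ d\rho$. Up to the sign of the second component, this is the moment map for the action of $S\times S$ by conjugation. As $S$ is simply transitive on $\CO$, we get a decomposition of Poisson manifolds
\begin{equation}\label{eq:split}
\X\cong\CO\times\X/(S\times S)\times\bar\CO,
\end{equation}
with $\CO$ symplectic.

The horizontal composition induces a composition on $\hat\CA$. Dually, if $\mu_R(\alpha_1)=\mu_L(\alpha_2)$, there is a unique $\alpha_1\alpha_2\in\X$ such that
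$$
(\alpha_1\alpha_2)(v_1\circ v_2)=\alpha_1(v_1)+\alpha_2(v_2).
$$
Indeed, the condition says that the right hand side vanishes on the kernel of $\circ$. This product satisfies $((s,t)\alpha_1)((t,t')\alpha_2)=(s,t')(\alpha_1\alpha_2)$, so it descends to an everywhere defined product on $\X/(S\times S)$.

\begin{proposition}\label{prop:poisson}
There is a diffeomorphism $G\cong\X/(S\times S)$ that respects the products and, up to an overall sign, the Poisson structures.
\end{proposition}

\bp
\emph{The map.} Let $g\in G$ have image $a\in P$. Choose a path $g(t)$ from $e$ to $g$ and write $u_t=g^{-1}\partial_tg=X_t+\xi_t$. Represent $v\in\hat\CA_a$ by a curve $\hat\gamma_z$ of squares with top $a$ that starts at $1_a$. Let $b'_z$ be the left side of $\hat\gamma_z$. Choose a smooth family of paths $p_z$ in $P$ from $e$ to the bottom of $\hat\gamma_z$, with $p_0$ the image of $g(t)$, and put $f(t,y)=b'_yp_y(t)$. Then $(t,y)\mapsto f(t,zy)$ is a filling, and $\hat\gamma_z$ is represented by it together with a number $r_z$. Define
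$$
\alpha_g(v)=\partial_zr_z|_{z=0}+\int_0^1\xi_t(Y)\,dt,\qquad Y=f^{-1}\partial_yf|_{y=0}.
$$

As $G$ and $P$ are simply connected, any two sets of choices are joined by a family with a parameter $\tau$. Write $u_\tau=g^{-1}\partial_\tau g=X_\tau+\xi_\tau$, which vanishes for $t=0,1$. We have
$$
\partial_\tau u_t=\partial_tu_\tau-[u_\tau,u_t],\qquad\partial_yX_t=\partial_tY+[X_t,Y],\qquad\partial_yX_\tau=\partial_\tau Y+[X_\tau,Y]
$$
at $y=0$, and the last two vectors lie in $\fp$. Integration by parts and~\eqref{eq:bracket} give
\begin{align*}
\partial_\tau\int_0^1\xi_t(Y)\,dt&=\int_0^1\big(\xi_t(\partial_yX_\tau)-\xi_\tau(\partial_yX_t)-\omega(X_\tau,X_t,Y)\big)\,dt\\
&=\int_0^1\big(\partial_y\psi_P(X_\tau,X_t)-\omega(X_\tau,X_t,Y)\big)\,dt.
\end{align*}
By~\eqref{eq:Theta} this equals $-\partial_z\Theta|_{z=0}=-\partial_\tau\partial_zr_z|_{z=0}$. So $\alpha_g(v)$ does not depend on the choices. Making them smoothly, we see that $\alpha_g(v)$ is linear in $v$ and smooth in $g$. Thus $\alpha_g\in\X$.

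Concatenation of paths gives $\alpha_{g_1g_2}=\alpha_{g_1}\alpha_{g_2}$. In particular, $\mu(\alpha_g)=\mu(\alpha_e)$ for all $g$. The fibre over $a$ of the set $\mu^{-1}(\mu(\alpha_e))$ is an affine space over the dual of $\hat\CA_a/(\R\oplus\fs\oplus\fs)$. Differentiating the right side $b$ of the square identifies this quotient with $\fq/\fs=\fh/\fp$. For $\xi\in\fp^\perp$ we have $\alpha_{g\exp\xi}-\alpha_g=\xi\circ db$. Hence $\alpha$ is a diffeomorphism of $G$ onto $\mu^{-1}(\mu(\alpha_e))\cong\X/(S\times S)$, and it respects the products.

\smallskip

\emph{The Poisson structure.} The graph of $\circ$ is a Lie subgroupoid of $\hat\Gamma^3$. The annihilator of its Lie algebroid is coisotropic, that is, the graph of the product on $\X$ is coisotropic in $\X\times\X\times\bar\X$. Its image under the Poisson submersion onto $G\times G\times\bar G$ is then coisotropic as well. So the Poisson structure induced on $G$ is multiplicative, and it remains to find its linearization at $e$.

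Interchange the roles of $P$ and $Q$, which changes the sign of $\Theta$. For $g^*\in G^*$ with image $b$, and a path to $g^*$ with logarithmic derivative $Y_y+\eta_y$, we get a covector
$$
\beta_{g^*}=dr-\int_0^1\eta_y(\cdot)\,dy
$$
at the horizontal unit over $b$. We regard it as conormal to the horizontal units, just as $\alpha_g$ is conormal to the vertical ones. The identity $\beta_{g_1^*g_2^*}(v_1v_2)=\beta_{g_1^*}(v_1)+\beta_{g_2^*}(v_2)$ holds for vectors with fixed left side by concatenation. It holds trivially for vectors tangent to the horizontal units, hence for all vertically composable vectors. So $\beta$ is a homomorphism of $G^*$ into the symplectic groupoid $T^*\hat\Gamma\rightrightarrows\hat\CA^*$.

Near the unit square use the logarithms $X,Y,Y',X'$ of the sides $a,b,b',a'$. Trivialize $\hat\Gamma$ by a smooth family of fillings whose sides are one-parameter subgroups and which is constant at the unit square. Passing from these fillings to the ones used above changes $r$ only by terms of third order. So for $u=X_0+\xi\in\g$ and $v=Y_0+\eta\in\g^*$,
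$$
\alpha_{\exp\eps u}=dr+\tfrac\eps2\,\xi(dY+dY')+O(\eps^2),\qquad\beta_{\exp\eps v}=dr-\tfrac\eps2\,\eta(dX+dX')+O(\eps^2).
$$
The base point of the first covector moves with velocity $X=X'=X_0$, $Y=Y'=0$, and that of the second with $Y=Y'=Y_0$, $X=X'=0$. Thus $\beta_e=\alpha_e$, and the canonical symplectic form $\Omega$ satisfies
\begin{equation}\label{eq:pairing}
\pm\Omega(d\alpha(u),d\beta(v))=\xi(Y_0)+\eta(X_0)=\langle u,v\rangle.
\end{equation}

For any symplectic groupoid, $\Omega$ identifies, up to sign, the Lie algebra of the isotropy group at a unit with the kernel of the Poisson tensor of the base at that point, equipped with the linearized bracket~\cite{CDW}. Restrict covectors from $\hat\CA^*$ to $\X$. By~\eqref{eq:split} the kernel for $\X$ at $\alpha_e$ is $T_e^*G$. So $d\beta$ gives, up to sign, a Lie algebra homomorphism from $\g^*$ to $T_e^*G$ with the linearized bracket. By~\eqref{eq:pairing} this is the canonical identification. Hence the linearization is $\pm\delta$.
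\ep

\section{The classical limit}\label{sec:limit}

By Proposition~\ref{prop:core} and Theorem~\ref{thm:lcqg} we have quantum groups $(M_\hbar,\Delta_\hbar)$ for all $\hbar>0$. We write $x\equiv y$ if $\|x_\hbar-y_\hbar\|=O(\hbar^\infty)$, and for $f\in C_c^\infty(G)$ we denote by $\tilde f$ its pull-back to $\X$.

Fix a self-adjoint $c\in\Psi(\hat S)$ satisfying~\eqref{eq:tail} and $\int_\CO\sigma(c)^2=1$. Put
$$
\cc=\lambda(c)\rho(\bar c)=\pi(c)\otimes1\otimes\overline{\pi(c)}.
$$
By Lemma~\ref{lem:calc}(ii), multiplication by $\cc$ preserves $\Psi(\hat\Gamma)$ and multiplies symbols by the function $\sigma(\cc)=(\sigma(c)\otimes\sigma(c))\circ\mu$. Choose $x_f\in\Psi(\hat\Gamma)$, depending on $f$ in a linear $*$-preserving way, with $\sigma(x_f)=\tilde f$ on the support of $\sigma(\cc)$. Define
\begin{equation}\label{eq:Q}
\CQ(f)=\int_{S\times S}\lambda_s\rho_t\,\cc\,x_f\,\cc\,\rho_t^*\lambda_s^*\,ds\,dt.
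\end{equation}
By~\eqref{eq:schur} and~\eqref{eq:weyl} the integral converges weakly, and its norm is bounded as $\hbar\to0$. It commutes with $\lambda$ and $\rho$, so it belongs to $M_\hbar$.

\begin{lemma}\label{lem:local}
There is $y_f\in\Psi(\hat\Gamma)$ with $\CQ(f)\cc\equiv y_f$ and $\sigma(y_f)=\tilde f\sigma(\cc)$.
\end{lemma}

\bp
Let $C\subset S$ be a large compact set. The part of~\eqref{eq:Q} over $C\times C$ lies in $\Psi(\hat\Gamma)$. Since $\tilde f$ is invariant and $\int\sigma(c)^2=1$, its symbol equals $\tilde f$ on the support of $\sigma(\cc)$. Let $y_f$ be its product with $\cc$. By the Cauchy--Schwarz inequality, the norm of $\CQ(f)\cc-y_f$ is at most
$$
\|x_f\|\;\Big\|\int_{S\times S}\Ad(\lambda_s\rho_t)(\cc^2)\Big\|^{1/2}\;\Big\|\int_{(S\times S)\setminus(C\times C)}\cc\Ad(\lambda_s\rho_t)(\cc^2)\,\cc\Big\|^{1/2}.
$$
The second factor is bounded, and the third is $O(\hbar^\infty)$ by~\eqref{eq:tail}.
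\ep

\begin{theorem}\label{thm:main}
Let $G$ be a complete simply connected Poisson--Lie group whose double has a Lagrangian ideal. Then $G$ has a quantization. It is given by the quantum groups $(M_\hbar,\Delta_\hbar)$ and the maps~\eqref{eq:Q}, after passing to the opposite algebras if the sign in Proposition~\ref{prop:poisson} is negative.
\end{theorem}

\bp
For $m\in M_\hbar$ we have $\|m\cc^j\|=\|m\|\,\|\cc\|^j$, and $\|\cc\|$ has a nonzero limit. So estimates for $m$ can be checked after multiplying by a power of $\cc$. Now (Q1) follows from Lemmas~\ref{lem:calc} and~\ref{lem:local}. For (Q2) we use that
$$
[\CQ(f_1),\CQ(f_2)]\cc^2\equiv[y_{f_1},y_{f_2}]
$$
and that, by~\eqref{eq:split}, $\{\tilde f_1\sigma(\cc),\tilde f_2\sigma(\cc)\}=\{\tilde f_1,\tilde f_2\}\sigma(\cc)^2$. In the same way, working on $\Gamma\times\Gamma$, we get $\|(\CQ\otimes\CQ)(F')\|\to\|F'\|_\infty$.

Denote by $w$ the operator in (Q3). It suffices to prove that
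\begin{equation}\label{eq:goal}
\limsup_{\hbar\to0}\|w\|\le C_0\|F-F'\|_\infty
\end{equation}
with $C_0$ independent of $F'$. Indeed, (Q3) then follows by approximating $F$ with elementary tensors and using the last limit.

For a kernel $x$ on $\hat S$ put $V_x=\Av\circ(1\otimes\lambda(x))$. By~\eqref{eq:fusion} this operator is bounded, with $\|V_x\|^2=d^{-1}\Tr\pi(x^*x)$. Write $F'=\sum_if_i'\otimes f_i''$ and consider
$$
y=y_{f_1}\otimes y_{f_2},\qquad y'=(\lambda(c)\otimes\rho(\bar c))\sum_iy_{f_i'}\otimes y_{f_i''},\qquad T=\tD(y_f)V_c\,y-V_c\,y'.
$$
Lemma~\ref{lem:local} gives $T\equiv\pi(c)^2\otimes w\otimes\overline{\pi(c)}^2\otimes\ell$, where $\ell$ is a functional on the two middle legs with $\|\ell\|^2=d^{-1}\Tr\pi(c)^6$. By~\eqref{eq:weyl} this number has a nonzero limit. So it is enough to prove~\eqref{eq:goal} for $T$ in place of $w$.

Let $\phi_\hbar$ be a semiclassical family on the untwisted group $S$ such that $\int\phi_\hbar=1$ for all $\hbar$. We take its symbol to have values in $[0,1]$ and support in a small neighbourhood of $0\in\fs^*$. The principal $S$-bundle $\Gamma_2\to S\backslash\Gamma_2$ has a contractible fibre, so it has a trivialization in which the units have coordinate $e\in S$. In~\eqref{eq:lift} take $k=y_f$, and for $\chi$ take $\phi_\hbar$ of this coordinate. Then $u$ is a semiclassical family on $\Gamma_2$, and
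$$
T=\Av\circ z,\qquad z=u\,(1\otimes\lambda(c))\,y-U(\phi)(1\otimes\lambda(c))\,y',
$$
where $U(\phi)=\int\phi_\hbar(s)U_s\,ds$.

By Lemma~\ref{lem:calc}(ii), $z$ is a semiclassical family on $\Gamma\times\Gamma$. Its symbol is
$$
\sigma(\phi)\big(\mu_L(\alpha_2)-\mu_R(\alpha_1)\big)\,B(\alpha_1,\alpha_2),
$$
where $B$ is a continuous compactly supported function that does not depend on $\phi$. On composable pairs $\sigma(y_f)$ enters $B$ through its value at $\alpha_1\alpha_2$. So if such a pair lies over $(g_1,g_2)\in G\times G$, then by Proposition~\ref{prop:poisson} the value of $B$ is $(F-F')(g_1,g_2)$ times a product of seven values of $\sigma(c)$. Shrinking the support of $\sigma(\phi)$, we can therefore arrange that
$$
\lim_{\hbar\to0}\|z\|\le\|\sigma(c)\|_\infty^7\|F-F'\|_\infty+\eps
$$
for any given $\eps>0$.

It remains to control the unbounded map $\Av$. Fix $c_1\in\Psi(\hat S)$ with full symbol $1$ near the microsupport of $c$. Then $z_0=z-(1\otimes\lambda(c_1))z$ is negligible, and $T=V_{c_1}z+\Av\circ z_0$. The norm of $V_{c_1}$ is bounded by~\eqref{eq:weyl}. Using a parametrix for a high power of a Laplacian on $\hat S$, write the delta function as $c_2*L+c_3$, with $c_2,c_3\in C_c(\hat S)$ and $L\in U(\hat\fs)$. Then
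$$
\Av\circ z_0=V_{c_2}(1\otimes d\lambda(L))z_0+V_{c_3}z_0.
$$
Here $\|V_{c_2}\|$ and $\|V_{c_3}\|$ are $O(d^{-1})$ by~\eqref{eq:schur}, and both are applied to negligible families. So $\Av\circ z_0\equiv0$, and~\eqref{eq:goal} follows.
\ep

\section{Nilpotent and solvable groups}\label{sec:appl}

\subsection{Verification of the hypotheses}

A Lie bialgebra is \emph{involutive} if $[\cdot,\cdot]\circ\delta=0$. This is the infinitesimal form of the identity $S^2=\iota$ for the antipode. A Lie algebra is \emph{completely solvable} if it is solvable and all operators $\ad x$ have real eigenvalues.

\begin{lemma}\label{lem:inv}
If $\g$ and $\g^*$ are unimodular, then $(\g,\delta)$ is involutive. If $(\g,\delta)$ is involutive, then $G$ is complete, and the same is true for the complexified Lie bialgebra.
\end{lemma}

\bp
Let $(e_i)$ and $(e^i)$ be dual bases of $\g$ and $\g^*$, and put $\nu=\sum_i[e_i,e^i]\in\fd$. For $x\in\fd$ we have $\langle\nu,x\rangle=\Tr(p\ad x|_\g)$, where $p$ is the projection onto $\g$ along $\g^*$. So $\nu=0$ if $\g$ and $\g^*$ are unimodular. The cobracket of $\fd$ is, up to sign, the coboundary of $\sum_ie_i\otimes e^i$. Hence $\ad\nu$ acts on $\g$ as $\pm[\cdot,\cdot]\circ\delta$, and on $\g^*$ as minus the transpose of this map. Thus involutivity means that $\nu$ is central.

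In that case $\langle\nu,\cdot\rangle$ integrates to a character of $D$. The analytic function $x\mapsto\det(p\Ad x|_\g)$ agrees with this character on the open set $G^*G$, hence on all of $D$. In particular, it has no zeros. So every orbit of $G^*\times G$ on $D$ is open. Therefore the product map is a covering, and so a diffeomorphism. The same proof works over $\C$.
\ep

\begin{theorem}\label{thm:classes}
A simply connected Poisson--Lie group $G$, as well as its dual $G^*$, has a quantization in each of the following cases:
\begin{enumerate}
\item[(i)] $\g$ is nilpotent and $G$ is complete;
\item[(ii)] $\g$ is completely solvable, $\fd$ is solvable and $G$ is complete;
\item[(iii)] $\g$ is completely solvable and $(\g,\delta)$ is involutive.
\end{enumerate}
In particular, this is so if $\g$ is nilpotent and $\g^*$ is unimodular, and for every Lie bialgebra with nilpotent double.
\end{theorem}

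\bp
Assumption~\ref{ass2} is symmetric in $G$ and $G^*$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:inv} we only have to find a Lagrangian ideal. Let $\fa$ be a maximal isotropic ideal of $\fd$ and $V=\fa^\perp/\fa$. The images $V_1$ of $\g\cap\fa^\perp$ and $V_2$ of $\g^*\cap\fa^\perp$ are Lagrangian subspaces of $V$, invariant under $\g$ and $\g^*$, respectively. The $\fd$-module $V$ has no nonzero isotropic submodules. So it suffices to prove that $V_2$ is $\fd$-invariant, since then $V=0$.

Every submodule of $V$ is nondegenerate, so $V$ is semisimple. The image of $\fd$ in $\mathfrak{so}(V)$ is thus the sum of a semisimple Lie algebra $\fr$ and a centre $\mathfrak z$ consisting of semisimple operators. The eigenvalues of an element of $\mathfrak z$ are purely imaginary, since those with positive real part define an isotropic submodule.

The $\g$-module $V_1$ is a subquotient of $\g$, and $V/V_1\cong V_1^*$. So in all three cases $\g$ acts on $V$ with real eigenvalues. Taking traces on the simple summands of $V\otimes\C$, we see that the image of $\g$ lies in $\fr$. Therefore the image of $\g^*$ projects onto $\mathfrak z$, and it is enough to show that $\fr$ preserves $V_2$. In case (ii) we have $\fr=0$ and are done. Let $R\subset GL(V)$ be the connected group with Lie algebra $\fr$.

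In case (i) the image $U\subset R$ of $G$ is unipotent. By completeness the orbits $RV_2$ and $UV_2$ in the Grassmannian coincide. An orbit of a connected unipotent group is contractible, so the stabilizer of $V_2$ in $R$ is connected and contains a maximal compact subgroup. The orbit is then a point or a symmetric space of noncompact type. A unipotent subgroup is conjugate into the nilpotent factor of an Iwasawa decomposition, so it is not transitive on such a space. Hence $RV_2$ is a point.

In case (iii) we use completeness over $\C$. The adjoint group of $\fr_\C$ is the product of the images of $G_\C$ and $G^*_\C$, and the first of them lies in a Borel subgroup. So the second, which we call $L$, is transitive on the flag variety. A Borel subgroup of $L$ fixes a point there. Hence a Levi subalgebra of the Lie algebra of $L$ has at least as many positive roots as $\fr_\C$. It then contains the nilradical of a Borel subalgebra of $\fr_\C$. Being stable under a compact real structure of $\fr_\C$, it also contains the opposite nilradical, and so equals $\fr_\C$. Thus the image of $\g^*$ projects onto $\fr$, and its derived algebra is $\fr$. So $\fr$ preserves $V_2$.
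\ep

\subsection{Kac algebras and symplectic leaves}

We denote by $C_0(G_\hbar)\subset M_\hbar$ the reduced C$^*$-algebra of the quantum group $(M_\hbar,\Delta_\hbar)$.

\begin{theorem}\label{thm:kac}
Under Assumption~\ref{ass2} the following hold for every $\hbar>0$.
\begin{enumerate}
\item[(i)] If $G$ and $G^*$ are unimodular, then $\vf$ is a left and right invariant trace, so $(M_\hbar,\Delta_\hbar)$ is a unimodular Kac algebra.
\item[(ii)] If $\fd$ is nilpotent, then the equivalence classes of irreducible representations of $C_0(G_\hbar)$ are in bijection with the symplectic leaves of $G$.
\end{enumerate}
\end{theorem}

\bp
(i) Let $\delta_H$, $\delta_P$ and $\delta_Q$ be the determinants of the adjoint representations. As $\g$ is an extension of $\fp$ by $(\fh/\fp)^*$, unimodularity means that $\delta_P^2=\delta_H$ on $P$ and $\delta_Q^2=\delta_H$ on $Q$. The weight $\Phi$ is defined by the transverse density $da/(db\,ds)$ of $\Gamma$, and it is a trace if this density is invariant.

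The groupoid $\Gamma$ is the pull-back to $P$ of the groupoid of the action $x\mapsto b'xb^{-1}$ of $Q\times Q$ on $H$. Let $dx$ be a left Haar measure on $H$. Since $\delta_Q^2=\delta_H$, the transverse density $\delta_H(x)^{1/2}dx/(db\,db')$ is invariant. Up to a constant, its pull-back is
$$
\delta_H(a)^{1/2}\det(\Ad a|_{\fh/\fp})^{-1}\frac{da}{db\,ds}=\frac{da}{db\,ds}.
$$
So $\Phi$ and $\vf$ are traces. The density on $H$ is preserved by inversion, so the mirror construction gives the same weight.

\smallskip

(ii) Let $\tilde B$ be the norm closure of the kernels in $N$, and let $\mathbb K$ denote the compact operators. By Assumption~\ref{ass} and square-integrability, $\pi(C^*(\hat S))=\mathbb K(\K)$. This algebra acts on $\tilde B$ by nondegenerate multipliers through $\lambda$, and similarly for $\rho$. Hence $\tilde B=\mathbb K(\K)\otimes B\otimes\mathbb K(\bar\K)$ for a C$^*$-algebra $B\subset M_\hbar$.

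Formula~\eqref{eq:slice} expresses $L_{\xi'}^*\tD(k)L_\xi$ as a horizontal convolution of $k$ with a coefficient of the regular representation. Using approximate units for the two compositions, we see that these operators span a dense subspace of $\tilde B$. So $B$ is the closed span of the elements $(\omega\otimes\iota)\Delta(m)$, where $m\in B$ and $\omega\in(M_\hbar)_*$.

By (i) the right Haar weight is the trace $\vf$. Slices of kernels give square-integrable elements of $B$ that span a dense subspace both in $B$ and in $L^2(M_\hbar,\vf)$. For square-integrable $m$ and $m'$, the elements $(\vf\otimes\iota)((m'\otimes1)\Delta(m))$ are the slices of the right multiplicative unitary. Their closed span is $C_0(G_\hbar)$~\cite{KV}. Therefore $B=C_0(G_\hbar)$.

Now $H$ is a unipotent group and $P$, $Q$ are algebraic subgroups. So the orbits $P\cap QaQ$ of $\Gamma$ are closed, and the isotropy groups of $\hat\Gamma$ are simply connected and nilpotent. For a groupoid with closed orbits and amenable isotropy groups, every irreducible representation is induced from an isotropy group~\cite{Cl}. Thus the irreducible representations of $\tilde B$ are classified by an orbit together with an irreducible representation of its isotropy group with central character $e^{ir/\hbar}$. By Kirillov's theorem~\cite{Ki} the latter correspond to the coadjoint orbits on which $1\in\R$ takes the value $1/\hbar$, or, after rescaling, the value $1$. The same pairs classify the symplectic leaves of $\X$, which are the orbits of the cotangent groupoid. By~\eqref{eq:split} these correspond to the leaves of $G$.
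\ep

\end{document}
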